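\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\ua}{\underline a}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Least volume of product tori]{The least volume of product Lagrangian tori under Hamiltonian isotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

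\begin{abstract}
We determine the infimum of volume in the Hamiltonian isotopy class of every product torus in $\C^n$, up to a factor depending only on $n$. The answer is arithmetic: it involves only the smallest area enclosed by a circle factor and the greatest common divisor of the differences of these areas. For the Clifford torus we prove the inequality conjectured by Oh up to the factor $0.3^n$. We also show that Oh's conjecture fails for some tori with only two distinct radii.
\end{abstract}

\maketitle

\section{Introduction}
Equip $\C^n$ with its standard symplectic form and metric, and let $\Ham(\C^n)$ be the group of compactly supported Hamiltonian diffeomorphisms. For $a\in(0,\infty)^n$, the product torus
$$T(a)=\{z\in\C^n:\pi|z_j|^2=a_j,\ j=1,\dots,n\}$$
is Lagrangian and has volume $(4\pi)^{n/2}\sqrt{a_1\cdots a_n}$. It is called a Clifford torus when all $a_j$ are equal. Oh introduced Hamiltonian stationary Lagrangian (HSL) submanifolds in order to minimize volume in a Hamiltonian isotopy class \cite{Oh1}, \cite{Oh2}. He showed that $T(a)$ is a stable HSL submanifold and conjectured that it attains
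$$V(a):=\inf\{\Vol(\phi(T(a))):\phi\in\Ham(\C^n)\}.$$

The direct method has not been able to evaluate this infimum. The compactness theorems of Chen and Warren \cite{CW} and of Chen and Ma \cite{CMa} apply to HSL submanifolds with bounded volume and total curvature, whereas a minimizing sequence has only bounded volume. For $n=2$, sharp inequalities for stationary competitors are given by Anciaux \cite{An} and by Lee and Yeon \cite{LY}.

In arbitrary dimension, Viterbo \cite{V2} bounded the displacement energy of a closed Lagrangian submanifold $L\subset\C^n$ by $C_n\Vol(L)^{2/n}$. This bounds $V(a)$ from below by a multiple of $(\min_j a_j)^{n/2}$. Such a bound does not see the larger circles, and it must lose a factor of order $n^{-n/2}$. Indeed, the Lagrangian $\{e^{i\theta}x:x\in S^{n-1}\}$ bounds no holomorphic disc of positive area less than $\pi/2$, and its volume is at most $(C/n)^{n/2}$. For the Clifford torus in $\mathbb{CP}^n$, Goldstein \cite{Go} obtained a bound of the correct exponential order from the nonvanishing of Floer homology. That argument is unavailable in $\C^n$, where every compact set is displaceable.

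Viterbo also observed that Chekanov's classification of product tori \cite{Ch} gives counterexamples to the conjecture when $n\ge3$. Iriyeh and Ono \cite{IO} showed in this way that $T(a)$ is never minimizing if the $a_j$ take at least three values. They left open the tori with one or two values.

Put $\ua=\min_ja_j$, and let $\Gamma(a)\subset\R$ be the group generated by the numbers $a_j-\ua$. Let $d(a)$ be the positive generator of $\Gamma(a)$ if this group is infinite cyclic, and let $d(a)=0$ otherwise. Define
$$V_*(a):=\Vol\big(T(\ua,\dots,\ua,\ua+d(a))\big)=(4\pi)^{n/2}\sqrt{\ua^{\,n-1}(\ua+d(a))}.$$

\vspace{.2cm}

We prove the following.

\begin{thm}\label{main}
For each $n$ there is $c_n>0$ such that, for all $a\in(0,\infty)^n$,
\begin{equation}\label{main1}
c_nV_*(a)\le V(a)\le\tfrac32V_*(a).
\end{equation}
If $d(a)=0$, which holds for the Clifford torus and, when $n\ge3$, for almost every $a$, then
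\begin{equation}\label{main2}
\kappa^nV_*(a)\le V(a)\le V_*(a),\qquad \kappa=(2\sqrt3\,\pi)^{-1/2}>0.3.
\end{equation}
\end{thm}

By (\ref{main2}), Oh's inequality for the Clifford torus, written for the length $\Vol^{1/n}$, holds up to a constant independent of $n$. We prove the same lower bound for all monotone Lagrangian tori, including the exotic ones (Theorem \ref{volume bound}). By (\ref{main1}), his inequality holds up to the factor $c_n$ for all tori $T(A,\dots,A,B)$ with $B\ge A$, however large $B$ is. This is a discontinuous phenomenon. For $B>1$ we have $V(1,1,B)\ge c_3(4\pi)^{3/2}\sqrt B$, while $V(1,1+\varepsilon,B)\le(4\pi)^{3/2}$ whenever $\varepsilon>0$ and $\varepsilon/(B-1)$ is irrational. The competitors behind the upper bound in (\ref{main1}) need not be product tori, and they give counterexamples among the tori left open in \cite{IO}.

\begin{cor}\label{two radii}
Suppose that the $a_j$ take exactly two values $A<B$, and that $B$ occurs $k\ge2$ times. If $B\ge2A$, or if $(B/A)^{k-1}\ge9/4$, then $T(a)$ does not minimize volume in its Hamiltonian isotopy class. In particular $T(1,2,2)\subset\C^3$ is not minimizing.
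\end{cor}

The constants in Theorem \ref{main} are not sharp, and we do not decide whether the Clifford torus is an exact minimizer.

The two lower bounds have different proofs. For (\ref{main2}) we show that a Hamiltonian image of $T(a)$ meets every product of $n$ planar grids whose cells have area less than $\ua$ (Theorem \ref{barrier}), and then apply integral geometry. Products of grids were studied for $n=2$ by Opshtein and Schlenk \cite{OS}. Their result applies to all closed Lagrangians, with a threshold given by the sum of the cell areas. For our tori the sum can be replaced by the maximum, and this removes the dependence on $n$. When each grid has a single cell, this is the known computation for a union of cylinders; see \cite{GH}, \cite{FL} and the earlier work \cite{CiM}. Our proof uses equivariant Morse theory of the action functional, following Ekeland and Hofer \cite{EH}.

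The number $d(a)$ enters because $\Gamma(a)$ is the group of symplectic areas of loops of Maslov index zero. Normalize $\ua=1$. To a Hamiltonian image $L$ of $T(a)$ we attach a complex of sheaves, using Guillermou's doubling \cite{Gu} and the quantization of Hamiltonian isotopies \cite{GKS}. Its generators carry the invariant ``action minus half the degree'' in $\R/d(a)\Z$. The volume of $L$ bounds the number of long bars, by a Crofton argument in the spirit of \cite{CGG}. If $\Vol(L)^2$ is much smaller than $d(a)$, the invariants of these bars leave a gap in the circle. The sheaf then splits approximately along the gap, and we show that the sheaf of a product torus cannot split in this way.

\vspace{.2cm}

Section \ref{Background} collects the known results that we use. The intersection theorem is proved in section \ref{grids}, and the sheaves are studied in section \ref{sheaves}. Sections \ref{d=0} and \ref{d>0} contain the proof of Theorem \ref{main}, and Corollary \ref{two radii} is derived at the end of section \ref{d>0}.

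Throughout, homology groups and sheaves have coefficients in $\Q$, and $B_r(x)$ is the open ball of radius $r$ about $x$. A Hamiltonian isotopy that is applied to a compact set is tacitly cut off so as to have compact support.

\section{Background}\label{Background}
\subsection{Product tori and monotone tori}
We use Chekanov's theorem only for the upper bounds.

\begin{thm}[\cite{Ch}, see also \cite{CS}]\label{Chekanov}
The tori $T(a)$ and $T(a')$ are Hamiltonian isotopic if and only if $a$ and $a'$ have the same minimum, this minimum occurs equally often in both, and $\Gamma(a)=\Gamma(a')$.
\end{thm}

A Lagrangian torus is {\sl monotone with constant $A>0$} if every loop on it of Maslov index $\mu$ encloses symplectic area $A\mu/2$. The Clifford torus $T(A,\dots,A)$ is an example.

\begin{dfn}
The class $\mathscr L_n(A)$ consists of the Hamiltonian images of the tori $T(a)\subset\C^n$ with $\ua=A$, together with all embedded monotone Lagrangian tori in $\C^n$ with constant $A$.
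\end{dfn}

This class is preserved by Hamiltonian isotopies. If $L\in\mathscr L_n(A)$, then the Cartesian power $L^r$ belongs to $\mathscr L_{nr}(A)$.

\subsection{The action functional}
Call a smooth function $F:\C^n\to\R$ {\sl admissible} if, for some $\lambda\in\R\setminus\Z$, the first and second derivatives of $F-\lambda\pi|z|^2$ are bounded. The action of a loop $x(s)=\sum_mx_me^{2\pi ims}$ of class $H^{1/2}$ is
$$\mathscr A_F(x)=\pi\sum_mm|x_m|^2-\int_0^1F(x(s))\,ds.$$
Fix an integer $N$ with $\sup\|D^2F\|<2\pi N$. Let $E$, $E^+$, $E^-$ be spanned by the modes with $|m|\le N$, $m>N$, $m<-N$ respectively. The saddle point reduction of \cite{AZ}, \cite{CZ} is
$$\Phi_F(x)=\min_{y^+\in E^+}\max_{y^-\in E^-}\mathscr A_F(x+y^++y^-),\qquad x\in E.$$
It has the following properties.
\begin{itemize}
\item[(R1)] $\Phi_F$ is smooth and invariant under the $S^1$-action by time shift, and $|\nabla\Phi_F|\to\infty$ at infinity. Its critical points correspond to the $1$-periodic solutions of $\dot x=i\nabla F(x)$, and the critical values are their actions. The Hessian at a critical point is the reduction of the second variation of $\mathscr A_F$, and has the same nullity.
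\item[(R2)] If $F\ge F'+c$, then $\Phi_F\le\Phi_{F'}-c$. If $F=\sum F_j(z_j)$, then $\Phi_F=\sum\Phi_{F_j}$. On the fixed point set $\C^n\subset E$ of constant loops, $\Phi_F=-F$.
\end{itemize}
Put $\nu=2n(N+1)$. At a critical point, let $\nu+\ind^-$ be the Morse index, and let $\nu+\ind^+$ be the Morse index plus the nullity. The numbers $\ind^\pm$ agree with the Conley--Zehnder index up to an error bounded in terms of $n$. In particular (see \cite{CZ}, \cite{V1}):
\begin{itemize}
\item[(R3)] There is $C_0=C_0(n)\ge0$ such that $\ind^+\le\mu+2C_0$ whenever the linearized flow along the orbit preserves a loop of Lagrangian planes of Maslov index $\mu$.
\end{itemize}

\begin{lem}\label{index}
Let $n=1$ and $I>0$, and let $F=f(\pi|z-c|^2)$ near the circle $\pi|z-c|^2=I$. If $f'(I)=\ell\in\Z$, then the orbits on this circle have action $\ell I-f(I)$, and
$$2\ell-2\le\ind^-\le\ind^+\le2\ell.$$
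\end{lem}

\begin{proof}
The orbits are $x(s)=c+x_\ell e^{2\pi i\ell s}$ with $\pi|x_\ell|^2=I$, which gives the action. Along them $D^2F=2\pi\ell\,\mathrm{Id}+\varkappa P(s)$, where $\varkappa$ is constant and $P(s)$ is the orthogonal projection onto $\R(x(s)-c)$. Replace $\varkappa$ by $\theta\varkappa$, $0\le\theta\le1$. For $\theta=0$ the reduced form is $\pi\sum_{|m|\le N}(m-\ell)|\xi_m|^2$, for which $\ind^-=2\ell-2$ and $\ind^+=2\ell$. If $\theta\varkappa\ne0$, the linearized time-one map is a nontrivial shear, so the nullity is one. Thus $\ind^\pm$ are constant for $\theta\in(0,1]$, and the bounds follow by semicontinuity at $\theta=0$.
\end{proof}

Let $\Phi$ be a smooth invariant function on $E$ with $|\nabla\Phi|\to\infty$. Let $s<t\le\infty$ be regular values, and let $P$ be the pair $(\{\Phi\le t\},\{\Phi\le s\})$. We write $H^{S^1}_*$ for Borel equivariant homology and use three standard facts.
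\begin{itemize}
\item[(M1)] $H_{\nu+i}(P)=0$ unless some critical point with value in $(s,t)$ has $\ind^-\le i\le\ind^+$. This follows by perturbing $\Phi$ to a Morse function.
\item[(M2)] There is a natural Gysin sequence
$$H_p(P)\to H^{S^1}_p(P)\xrightarrow{\ u\ }H^{S^1}_{p-2}(P)\to H_{p-1}(P).$$
In particular, if $H_p(P)=0$ for all $p\le p_0$, the same holds for $H_p^{S^1}(P)$.
\item[(M3)] (Localization.) In degrees greater than $\dim E$, the inclusion of the fixed point pair $P\cap\C^n$ into $P$ is an isomorphism on $H^{S^1}_*$.
\end{itemize}

\subsection{Sheaves}
Our reference is \cite{KS}. We work in the unbounded derived category $D(X)$ of sheaves on a manifold $X$, to which microsupport theory extends by \cite{RS}. Ext groups between sheaves on $X$ vanish in degrees greater than $3\dim X+1$ \cite[Exercise III.2]{KS}.

Let $(x,t;\xi,\eta)$ be the coordinates on $T^*(\R^m\times\R)$, and let $SS^+(\cF)$ be the part of the microsupport of $\cF$ in $\{\eta>0\}$. We say that $(x,t;\xi,\eta)$ {\sl lies over} $(x,\xi/\eta)\in T^*\R^m=\C^m$. Let $*$ denote convolution in $t$. Tamarkin's category $\mathcal D(\R^m)$ consists of the $\cF\in D(\R^m\times\R)$ for which $\cF*\Q_{[0,\infty)}\to\cF$ is an isomorphism \cite{Ta}, \cite{GS}. Write $\cF_x$ for the restriction to $\{x\}\times\R$, and $\cF\{c\}$ for the image of $\cF$ under $t\mapsto t+c$. For $c\ge0$, the map $\Q_{[0,\infty)}\to\Q_{[c,\infty)}$ induces a natural morphism
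$$\tau_c:\cF\to\cF\{c\}.$$
On stalks it maps $\cF_{(x,t)}$ to $\cF_{(x,t-c)}$.

We call $(t,j)$ a {\sl jump} of $\cF_x$ if $H^j(R\Gamma_{[t,\infty)}\cF_x)_t\ne0$. For example, the jumps of $\Q_{[s,s')}$ are $(s,0)$ and $(s',1)$. If $\cF_x$ is locally constant off a closed discrete set, the fibre of $\cF_{(x,t)}\to\cF_{(x,t-c)}$ is an iterated extension of the complexes $(R\Gamma_{[t',\infty)}\cF_x)_{t'}$ with $t-c<t'\le t$.

The following facts will be applied to objects whose $SS^+$ lies over a compact set.
\begin{itemize}
\item[(S1)] The set $SS^+$ of the external convolution of $\cF_1$ and $\cF_2$ is contained in the closure of the set of $(x_1,x_2,t_1+t_2;\xi_1,\xi_2,\eta)$ with $(x_i,t_i;\xi_i,\eta)\in SS^+(\cF_i)$. See \cite{Ta}, \cite{GS}.
\item[(S2)] A compactly supported Hamiltonian isotopy of $T^*\R^m$ with time-one map $\psi$ induces an autoequivalence $K_\psi$ of $D(\R^m\times\R)$. It preserves $\mathcal D(\R^m)$, commutes with $\{c\}$ and $\tau_c$, and moves $SS^+$ by a homogeneous lift $\hat\psi$ of $\psi$ which commutes with translations of $t$. Both $K_\psi$ and its inverse are given by bounded kernels supported in a set $\{|t-t'|\le C\}$. See \cite{GKS}, \cite{GS}, \cite[Section 3]{AI}.
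\item[(S3)] Let $\Lambda\subset\{\eta>0\}$ be a closed conic Lagrangian submanifold and $P\in\Lambda$. An object with $SS^+(\cF)\subset\Lambda$ has a microlocal stalk $\mu_P(\cF)\in D(\Q)$, defined up to a shift of degree. Up to a shift, it is unchanged when $P$ moves along a path in $\Lambda$, and when $(\cF,\Lambda,P)$ is replaced by $(K_\psi\cF,\hat\psi\Lambda,\hat\psi P)$. All these shifts are indices of Maslov type and do not depend on $\cF$. If, above a neighborhood of the base point $(x,t)$ of $P$, the set $\Lambda$ is the conormal of a single graph, one can take $\mu_P(\cF)=(R\Gamma_{[t,\infty)}\cF_x)_t$. See \cite[Section 7.5]{KS}.
\item[(S4)] Suppose that $|\xi/\eta-\xi_0|\le R$ on the part of $SS^+(\cF)$ above $B_r(x)$. If $y\in B_r(x)$ and $c>R|y-x|$, then $\tau_{2c}:\cF_{(x,t)}\to\cF_{(x,t-2c)}$ factors through the stalk of $\cF$ at $(y,\,t-c+\langle\xi_0,x-y\rangle)$. For $\xi_0=0$ this is the interleaving estimate of \cite[Section 4]{AI}, applied along the segment from $x$ to $y$. The general case follows by using $t+\langle\xi_0,x\rangle$ in place of the coordinate $t$.
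\end{itemize}

\section{Intersections with products of grids}\label{grids}
This section is devoted to the following theorem.

\begin{thm}\label{barrier}
Let $L\in\mathscr L_n(A)$. Let $Z_1,\dots,Z_n\subset\C$ be closed sets such that every component of each $\C\setminus Z_j$ is simply connected and has area less than $A$. Then $L$ intersects $Z_1\times\cdots\times Z_n$.
\end{thm}

Suppose that it does not. Exhaust the components of $\C\setminus Z_j$ by smooth closed discs. By compactness of $L$ we find, for each $j$, finitely many disjoint closed discs, all of area at most some $\alpha<A$, with the following property: each $z\in L$ has a coordinate $z_j$ in the interior of a disc of the $j$-th family. After applying a Hamiltonian diffeomorphism in each coordinate plane, we may assume that all these discs are round.

For a disc $D$ of the $j$-th family, with center $c$ and area $\alpha_D$, choose a smooth convex function $g_D$ which has slope $-1$ near $0$, is positive on $[0,\alpha_D)$, and vanishes on $[\alpha_D,\infty)$. Let $G(z)$ be the sum of the functions $g_D(\pi|z_j-c|^2)$ over all $j$ and $D$. Then $G$ is bounded, $G\ge0$, and $G>0$ on $L$.

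Choose $R$ so large that all the discs lie in $\{\pi|\zeta|^2<R\}$ and that the polydisc $\Delta=\{z:\pi|z_j|^2<R\text{ for all }j\}$ contains $L$. If $L=\phi_1(T(a))$ for a Hamiltonian isotopy $\phi_s$, we also require $\Delta$ to contain $T(a)$ and the support of the isotopy. Let $q$ be a smooth convex function with $q=0$ on $(-\infty,R]$ and $q'=1/2$ near $+\infty$. Put
$$F_0=\sum_jq(\pi|z_j|^2),\qquad F_1=F_0-\lambda G.$$

The parameters are chosen in the following order. First fix an integer $k$ with $\alpha(k+n)<A(k-C_0)$. Next, $\lambda>1$ is a large non-integer, specified below, and $N$ is large enough for all the Hamiltonians that occur. Then $t$ is a regular value of all the reduced functions, with
\begin{equation}\label{choice of t}
\alpha(k+n)<t<A(k-C_0).
\end{equation}
Finally $b$ is very large. Write $X_F^s=\{\Phi_F\le s\}$ and $P_F=(X_F^t,X_F^{-b})$.

\begin{lem}\label{classes}
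For $l\ge0$ the group $H^{S^1}_{\nu+2l}(P_{F_0})$ is one-dimensional, with generators $y_l$ satisfying $uy_{l+1}=y_l$. Moreover:
\begin{itemize}
\item[(i)] for large $l$ and any $z\in\Delta$, the class of the fixed point pair that corresponds to $y_l$ under {\rm(M3)} has nonzero image in $H_*^{S^1}(\C^n,\C^n\setminus\{z\})$;
\item[(ii)] $y_k$ lies in the image of $H_*^{S^1}(P_{F_1})$.
\end{itemize}
\end{lem}

\begin{proof}
The only critical value of $\Phi_{F_0}$ is $0$, so $P_{F_0}$ has the homology of $(E,X_{F_0}^{-b})$. By (R2), both $\Phi_{F_0}$ and $\Phi_{F_1}$ differ by a bounded amount from $\pi\sum_{|m|\le N}(m-\frac12)|x_m|^2$, a nondegenerate form of index $\nu$. Comparing sublevel sets below all critical values, we see that the inclusion $(E,X_{F_1}^{-b})\subset(E,X_{F_0}^{-b})$ is a homology isomorphism, and that the homology of these pairs is $\Q$, placed in degree $\nu$. The first assertion now follows from (M2).

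The fixed point pair of $P_{F_0}$ is $(\C^n,\{F_0\ge b\})$. Since $\{F_0<b\}$ is a bounded convex neighborhood of $z$, the inclusion of this pair into $(\C^n,\C^n\setminus\{z\})$ is a homology isomorphism. This proves (i).

For (ii), note that $F_1$ is a sum of functions of one complex variable. We claim that each orbit of a summand satisfies
$$\text{action}\le\ell\alpha,\qquad\ind^-\ge2\ell-2$$
for some integer $\ell$. Outside the open discs the orbits are constant, the action and the Hessian of the Hamiltonian vanish, and we take $\ell=0$. Inside a disc $D$ the profile $f=-\lambda g_D$ is concave and $f(\alpha)=0$, so
$$If'(I)-f(I)\le\alpha f'(I).$$
For the nonconstant orbits the claim follows from Lemma \ref{index}. At the center the action is at most $\alpha\lambda$ and $\ind^-=2\lfloor\lambda\rfloor$, so we take $\ell=\lceil\lambda\rceil$.

Summing over the $n$ variables, we get $\ind^-\ge2\Phi_{F_1}/\alpha-2n$ at every critical point of $\Phi_{F_1}$. By (\ref{choice of t}), those with value above $t$ have $\ind^->2k$. Hence $H^{S^1}_{\nu+2k}(E,X_{F_1}^t)=0$ by (M1) and (M2). Therefore $H^{S^1}_{\nu+2k}(P_{F_1})$ maps onto $H^{S^1}_{\nu+2k}(E,X_{F_1}^{-b})=\Q y_k$.
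\end{proof}

\begin{proof}[Proof of Theorem \ref{barrier} for $L=\phi_1(T(a))$]
Let $h$ be a smooth convex function with $h(0)=0$, $h>0$ elsewhere, and $h'=1$ on $[R-\max_ja_j,\infty)$. Put
$$H=\sum_jh(\pi|z_j|^2-a_j),\qquad H_s=\lambda H\circ\phi_s^{-1}.$$
Then $H\circ\phi_s^{-1}\ge F_0$, because $F_0=0$ on $\Delta$ and $\phi_s$ is the identity outside $\Delta$. It follows that
$$H_1-F_1\ge(\lambda-1)(H\circ\phi_1^{-1}+G).$$
The last factor is positive and proper. Choose $\lambda$ so large that $H_1\ge F_1+Ak+1$.

The critical values of $\Phi_{H_s}$ do not depend on $s$, since the action of an orbit is invariant under conjugation. Choose a regular value $-\delta\in(-1,0)$ and put $Q_s=(X_{H_s}^t,X_{H_s}^{-\delta})$. By (R2) we have $P_{F_1}\subset P_{F_0}\subset Q_s$ and $X_{F_1}^t\subset X_{H_1}^{-\delta}$. So Lemma \ref{classes}(ii) shows that $y_k$ maps to zero in $H_*^{S^1}(Q_1)$.

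The function $\Phi_{H_s}$ is continuous in $s$ in the uniform norm. For $s'$ close to $s$, the pair $Q_s$ is therefore contained in a pair of slightly higher sublevel sets of $\Phi_{H_{s'}}$, which has the same homology as $Q_{s'}$. The same holds with $s$ and $s'$ exchanged. Thus the vanishing of the image of $y_k$ is locally constant in $s$, and
\begin{equation}\label{vanishing}
y_k\text{ maps to zero in }H_*^{S^1}(Q_0).
\end{equation}

We now contradict (\ref{vanishing}). Write $\Phi_{H_0}=\sum\Phi_j$, where $\Phi_j$ has the convex profile $f(I)=\lambda h(I-a_j)$. Each $\Phi_j$ has finitely many critical values. The origin and the orbits with $f'(I)=\ell<0$ have negative action. If $\ell\ge0$, then convexity and $f(a_j)=0$ give $\ell I-f(I)\ge\ell a_j\ge\ell A$. By Lemma \ref{index},
\begin{equation}\label{index-action}
\ind^+\le2\Phi_j/A\quad\text{at the critical points of $\Phi_j$ with }\Phi_j\ge0.
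\end{equation}
Choose a smooth function $\chi$ with $\chi'\ge1$ and $\chi(r)=r$ for $r\ge0$, and put $\widetilde\Phi=\sum\chi\circ\Phi_j\le\Phi_{H_0}$. This function has the same critical points and indices as $\Phi_{H_0}$. We take $\chi$ so steep that $\widetilde\Phi<-1$ at every critical point where some $\Phi_j$ is negative. Then the pair
$$\widetilde Q=(\{\widetilde\Phi\le t\},\{\widetilde\Phi\le-\delta\})\supset Q_0$$
satisfies $H_{\nu+i}(\widetilde Q)=0$ for $i\ge2k$, by (\ref{choice of t}), (\ref{index-action}) and (M1). By (M2), $u$ is injective on $H^{S^1}_{\nu+2l}(\widetilde Q)$ for $l>k$. So (\ref{vanishing}) implies that every $y_l$ with $l\ge k$ maps to zero in $H_*^{S^1}(\widetilde Q)$.

On the other hand, $\widetilde\Phi(z)=0$ for $z\in T(a)$, so the fixed point pair of $\widetilde Q$ is contained in $(\C^n,\C^n\setminus\{z\})$. By (M3) and Lemma \ref{classes}(i), the image of $y_l$ in $H_*^{S^1}(\widetilde Q)$ is nonzero for large $l$. This is a contradiction.
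\end{proof}

\begin{proof}[Proof of Theorem \ref{barrier} for monotone $L$]
Choose a Weinstein neighborhood of $L$ inside $\Delta\cap\{G>0\}$, with coordinates $(\vartheta,p)\in T^*(\R^n/\Z^n)$. Let $g\ge0$ be a smooth nonincreasing function of $|p|$, compactly supported in this neighborhood and equal to $Ak$ near $L$. Choose $\lambda$ with $\lambda G\ge g$, and put $F_2=F_0-g$. Then $P_{F_1}\subset P_{F_2}\subset P_{F_0}$, so $y_k$ comes from $H_*^{S^1}(P_{F_2})$.

An orbit of $F_2$ in the neighborhood has constant $p$ and projects to a loop on $L$, of Maslov index $\mu$ say. Its action is
$$A\mu/2-\langle p,\nabla g\rangle+g\ge A\mu/2.$$
The flow preserves the tori $\{p=\text{const}\}$, so $\ind^+\le\mu+2C_0$ by (R3). All other orbits are constant, with action $0$ and $\ind^+=0$. By (\ref{choice of t}) and (M1), $H_{\nu+i}(P_{F_2})=0$ for $i\ge2k$. By (M2), $u$ maps onto $H^{S^1}_{\nu+2l}(P_{F_2})$ for $l\ge k$. Hence every $y_l$ with $l\ge k$ comes from $P_{F_2}$, and for large $l$ it comes from the fixed point pair of $P_{F_2}$. That pair misses $L$, because $\Phi_{F_2}=Ak>t$ on $L$. This contradicts Lemma \ref{classes}(i).
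\end{proof}

\section{Sheaves on product tori}\label{sheaves}
In this section we attach a sheaf to each Hamiltonian image of a product torus. We show that its jumps fall into few classes modulo $d$ (Lemma \ref{defect}), and that it does not split approximately (Proposition \ref{no gap}).

\subsection{The circle}
Let $b=\pi r^2\ge1$. For $|x|\le r$ and $l\in\Z$, put
$$g(x)=\int_x^r\sqrt{r^2-s^2}\,ds,\qquad f_{2l}=lb-g,\qquad f_{2l+1}=lb+g.$$
The function $g$ decreases from $b/2$ to $0$. We have
\begin{equation}\label{symmetry}
f_k\le f_{k+1},\qquad f_{k+1}(x)=f_k(-x)+b/2,\qquad f_{k+2}=f_k+b.
\end{equation}
The graphs of the $f_k$ form the front of a Legendrian lift of the circle $T(b)$. Let
$$\cE_k=\Q_{\{|x|\le r,\ f_k(x)\le t<f_k(x)+1/2\}}.$$
The natural maps $\cE_k\to\cE_{k+1}$ are the identity where both stalks are nonzero. The composite of two consecutive ones vanishes, since $b>1/2$. Let $\cG_b\in\mathcal D(\R)$ be the resulting complex, with $\cE_k$ in degree $k$. This is an explicit case of the doubling in \cite{Gu}. The sheaves $\cE_k$ are acyclic for convolution with $\Q_{[c,\infty)}$, so $\tau_c$ acts on $\cG_b$ term by term. In particular $\tau_{1/2}=0$ on $\cG_b$.

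The cohomology sheaves are $\cH^k(\cG_b)=\Q_{Y_k}$, where
$$Y_k=\{\max(f_k,f_{k-1}+\tfrac12)\le t<\min(f_k+\tfrac12,f_{k+1})\}.$$
Over $|x|<r$, the set $SS^+(\cG_b)$ lies in the conormals of the graphs of $f_k$ and $f_k+\frac12$. Near $x=\pm r$ the $\Q_{Y_k}$ are standard cusp sheaves with disjoint supports, and the microsupport of such a sheaf is the closure of the conormal of the cusp curve \cite[Example 5.3.4]{KS}. So $SS^+(\cG_b)$ lies in the cones over two Legendrian lifts of $T(b)$ which differ by $1/2$ in $t$.

\begin{lem}\label{rigid}
Let $e:\cG_b\to\cG_b\{1/8\}$ be a morphism. Then there is $\lambda\in\Q$ such that $\cH^k(e)=\lambda\,\cH^k(\tau_{1/8})$ for all $k$.
\end{lem}

\begin{proof}
The vertical slices of $Y_k$ are intervals of length $\min(\frac12,2g,b-2g)$. Thus the intersection of $Y_k$ with its translate by $1/8$ is nonempty and connected. It follows that $\cH^k(e)=\lambda_k\cH^k(\tau_{1/8})$ for a unique $\lambda_k\in\Q$. By (\ref{symmetry}) it suffices to prove $\lambda_0=\lambda_1$.

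In the strip $0<t<1/2$ only $\cE_0$ and $\cE_1$ are nonzero. On the horizontal line at height $t$, they are the constant sheaves on the half-open interval $\{g<\frac12-t\}$ and on the closed interval $\{g\le t\}$ respectively. Let $\varpi(x,t)=t$. Then $R\varpi_!\cG_b$ is the constant sheaf $\Q[-1]$ on $(0,\frac12)$, and $R\varpi_!\tau_{1/8}$ is an isomorphism on $(\frac18,\frac12)$. So $R\varpi_!e=\lambda R\varpi_!\tau_{1/8}$ on this interval, for a constant $\lambda$.

On a horizontal line with $\frac18<t<\frac14$, both $\cG_b$ and $\cG_b\{1/8\}$ are concentrated in degree $0$. Hence $e=\lambda_0\tau_{1/8}$ on this line, and $\lambda=\lambda_0$. On a line with $\frac38<t<\frac12$, both are concentrated in degree $1$, and so $\lambda=\lambda_1$.
\end{proof}

\subsection{Hamiltonian images of product tori}
Let $d>0$ be rational. Let $b_1,\dots,b_m\in1+d\,\Z_{\ge0}$, not all equal to $1$, and write $T=T(b_1,\dots,b_m)$. Let $\cG\in\mathcal D(\R^m)$ be the external convolution of $\cG_{b_1},\dots,\cG_{b_m}$. For $\psi\in\Ham(\C^m)$ put
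$$\widehat L=\psi(T),\qquad\cF=K_\psi\cG.$$
Then $\tau_{1/2}=0$ on $\cG$ and on $\cF$. Let $\mathscr N(x)$ be the number of points of $\widehat L$ in $T_x^*\R^m$.

\begin{lem}\label{defect}
For almost every $x\in\R^m$ there is a set $J(x)\subset\R$, a union of at most $\mathscr N(x)$ cosets of $d\Z$, such that
$$\cH^j(\cF)_{(x,t)}\ne0\quad\Longrightarrow\quad t-j/2\in J(x)+[0,\tfrac12].$$
\end{lem}

\begin{proof}
The group $\Pi=\frac12\Z+d\Z$ is discrete and contains all $b_i$. By (S1), $SS^+(\cG)$ lies in the cone $\Lambda$ over a Legendrian lift of $T$ which is invariant under translation by $\Pi$ and is a $\Pi$-covering of $T$. By (S2), $SS^+(\cF)$ lies in $\hat\psi\Lambda$, which is related in the same way to $\widehat L$.

Call $x$ {\sl generic} for $\widehat L$ if it is a regular value of $\widehat L\to\R^m$ and no two sheets of the front of $\hat\psi\Lambda$ cross above $x$. Sheets that belong to different points of $\widehat L$ have different slopes, because $\widehat L$ is embedded. Hence almost every $x$ is generic. At such $x$, the complex $\cF_x$ is locally constant off a closed discrete set, and each of its jumps belongs to exactly one point of $\widehat L\cap T_x^*\R^m$. We claim that
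\begin{equation}\label{one coset}
\begin{gathered}
t-j/2\text{ is constant modulo }d\\
\text{on the jumps $(t,j)$ that belong to one point.}
\end{gathered}
\end{equation}

First let $\psi$ be the identity, and let $x$ be a generic point in the projection of $T$. The jumps of $(\cG_{b_i})_{x_i}$ are $(f_k(x_i),k)$ and $(f_k(x_i)+\frac12,k+1)$. For both, $t-j/2=f_k(x_i)-k/2$. The point of the circle is determined by the parity of $k$, and replacing $k$ by $k+2$ changes this number by $b_i-1\in d\Z$. Each $(\cG_{b_i})_{x_i}$ is a direct sum of shifted constant sheaves on intervals $[s,s')$. Under convolution of such complexes, the positions and the degrees of the jumps add. This proves (\ref{one coset}) in the present case.

In terms of microlocal stalks, (\ref{one coset}) says that
$$\{c-j/2:\ c\in\Pi,\ H^j\mu_P(\cF\{-c\})\ne0\}$$
lies in one coset of $d\Z$, where $P$ is any point of $\hat\psi\Lambda$ over the given point of $\widehat L$. This property is not affected by a common shift of the complexes $\mu_P(\cF\{-c\})$. Apply (S3) to all the objects $\cG\{-c\}$, $c\in\Pi$, which have microsupport in the same $\Lambda$. Since $T$ is connected, the property passes from one point of $\Lambda$ to all points of $\Lambda$, and then to all points of $\hat\psi\Lambda$. This proves (\ref{one coset}).

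For generic $x$, let $J(x)$ be the union of the cosets in (\ref{one coset}). If $\cH^j(\cF)_{(x,t)}\ne0$, then $\tau_{1/2}=0$ is not injective on this group. So $\cF_x$ has a jump $(t',j)$ with $t-\frac12<t'\le t$.
\end{proof}

\begin{prop}\label{no gap}
Let $M=3m+7$ and $\epsilon=1/(8M)$. For every bounded continuous function $h:\R^m\to\R$, there are $(x,t)$ and $j$ such that
$$|t-j/2-h(x)|\le M\quad\text{and}\quad\tau_\epsilon\ne0\text{ on }\cH^j(\cF)_{(x,t)}.$$
\end{prop}

\begin{proof}
Suppose that this fails for $h$. We split $\tau_{1/8}$ into two parts and contradict Lemma \ref{rigid}.

{\sl Step 1: truncation at a variable degree.} For a continuous function $p$ on $X=\R^m\times\R$, let $D^{<p}$ consist of the $\cA\in D(X)$ with $\cH^j(\cA)_w=0$ unless $j<p(w)$. Define $D^{\ge p}$ similarly. For a complex $\cA$ with differential $\partial$, the subsheaves
$$(\cA^j)_{\{j+1<p\}}+(\ker\partial^j)_{\{j<p\}}\subset\cA^j$$
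form a functorial subcomplex $\sigma_{<p}\cA$. On each stalk this is an ordinary truncation. Thus $\sigma_{<p}\cA\in D^{<p}$, the quotient lies in $D^{\ge p}$, and we obtain a $t$-structure on $D(X)$, as in \cite{BBD}. The stalk functors are exact and jointly conservative on its heart. So a morphism in the heart vanishes if it vanishes on stalks.

We claim that
\begin{equation}\label{ext}
\Hom(\cB,\cA[1])=0\qquad\text{for }\cB\in D^{\ge p},\ \cA\in D^{<p-M}.
\end{equation}
The supports of $\cH^j(\cB)$ and $\cH^i(\cA)$ lie in the closed sets $\{p\le j\}$ and $\{p\ge i+M\}$, which are disjoint unless $j-i\ge M$. Ext groups of sheaves on $X$ vanish in degrees at least $M-2$. Hence $\Hom(\cB,\cA[l])=0$ for $l\ge-2$ when $\cA$ and $\cB$ are bounded. In general, $\cB$ is the homotopy colimit of its ordinary truncations from above, and $\cA$ is the homotopy limit of its ordinary truncations from below. Morphisms between such truncations involve only a bounded range of degrees. The two Milnor exact sequences then give (\ref{ext}).

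{\sl Step 2: the splitting.} Take $p(x,t)=2(t-h(x))$, and put $\cF_i=\cF\{i\epsilon\}$. By our assumption, for $0\le i<M$ the morphism $\tau_\epsilon:\cF_i\to\cF_{i+1}$ vanishes on the stalks of $\cH^j$ at all points where $p-M\le j<p$. So the induced morphism
$$\sigma_{<p-i}\cF_i\to\sigma_{<p-i}\cF_{i+1}$$
is zero on the top cohomology object of the $t$-structure, and it lifts to $\sigma_{<p-i-1}\cF_{i+1}$. Composing these lifts, we find that the restriction of $\tau_{1/8}$ to $\sigma_{<p}\cF$ factors through $\cA:=\sigma_{<p-M}\cF_M$.

Let $\cB\in D^{\ge p}$ be the cone of $\sigma_{<p}\cF\to\cF$. By (\ref{ext}), the morphism $\sigma_{<p}\cF\to\cA$ extends to $\cF$. Let $e_1:\cF\to\cA\to\cF\{1/8\}$ be the composite. Then $\tau_{1/8}-e_1$ vanishes on $\sigma_{<p}\cF$, so it factors through $\cB$.

{\sl Step 3: return to the circle.} Put $e=K_\psi^{-1}(e_1):\cG\to\cG\{1/8\}$. Since $h$ is bounded, the bounds on the kernel in (S2) give
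$$K_\psi^{-1}\cA\in D^{<2t+C},\qquad K_\psi^{-1}\cB\in D^{\ge2t-C}$$
for some $C>0$, which may depend on $\psi$ and $h$. Therefore, on $\cH^j(\cG)_{(x,t)}$,
\begin{equation}\label{two ends}
e=0\ \text{ if }t-j/2\le-C,\qquad e=\tau_{1/8}\ \text{ if }t-j/2\ge C.
\end{equation}
Choose an index $i_0$ with $b:=b_{i_0}>1$, and restrict to $x_i=0$ for all $i\ne i_0$. Each $(\cG_{b_i})_0$ is a direct sum of translates and shifts of $\Q_{[0,1/2)}$. Since $\tau_{1/2}=0$ on $\cG_b$, we have
$$\cG_b*\Q_{[0,1/2)}\cong\cG_b\oplus\cG_b\{1/2\}[-1].$$
So a translate and shift of $\cG_b$ is a direct summand of the restriction of $\cG$. The corresponding component of $e$ is a morphism $\cG_b\to\cG_b\{1/8\}$ which satisfies (\ref{two ends}), with a larger $C$.

On $Y_k$ we have $t-k/2=k(b-1)/2+O(b)$, which tends to $\pm\infty$ as $k\to\pm\infty$. The constant $\lambda$ of Lemma \ref{rigid} must therefore equal both $0$ and $1$, a contradiction.
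\end{proof}

\section{Proof of Theorem \ref{main} for $d(a)=0$}\label{d=0}
We first turn Theorem \ref{barrier} into a volume bound.

\begin{thm}\label{volume bound}
Every $L\in\mathscr L_n(A)$ satisfies
$$\Vol(L)\ge\big(2A/\sqrt3\big)^{n/2}=\kappa^n\Vol(T(A,\dots,A)).$$
\end{thm}

\begin{proof}
Let $\alpha<A$, and let $Z\subset\C$ be the union of the edges of a tiling by regular hexagons of area $\alpha$. Let $\Theta$ be its lattice of translations. The length of $Z$ per unit area is $\rho=12^{1/4}\alpha^{-1/2}$.

For $U\in U(n)$ and $v\in\C^n$, the torus $UL+v$ belongs to $\mathscr L_n(A)$, so it meets $Z^n$. Hence the map
$$L\times(Z/\Theta)^n\to(\C/\Theta)^n,\qquad(z,w)\mapsto w-Uz,$$
is onto. The faces of $Z^n$ are Lagrangian, and $U(n)$ acts transitively on Lagrangian planes. So the Jacobian of this map, averaged over $U$, is the constant
$$j_n=\int_{U(n)}|\det\operatorname{Im}U|\,dU,$$
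where $dU$ is the Haar probability measure. The area formula gives
\begin{equation}\label{Crofton}
1\le j_n\rho^n\Vol(L).
\end{equation}

Two generic unitary images of $\mathbb{RP}^n$ in $\mathbb{CP}^n$ meet in $n+1$ points. The Poincar\'e formula \cite{Ho} therefore gives
$$j_n=\frac{(n+1)\Vol(\mathbb{CP}^n)}{\Vol(\mathbb{RP}^n)^2}=\frac{(n+1)\,\Gamma(\frac{n+1}2)^2}{\pi\,n!},$$
where $\Gamma$ is Euler's function. By Stirling's formula, $j_n^{1/n}\to1/2$. Apply (\ref{Crofton}) to $L^r\in\mathscr L_{nr}(A)$, take $r$-th roots, and let $r\to\infty$. We obtain $\Vol(L)\ge(2/\rho)^n=(2\alpha/\sqrt3)^{n/2}$. Finally let $\alpha\to A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $d(a)=0$]
The lower bound is Theorem \ref{volume bound}. The upper bound is trivial if $\Gamma(a)=0$. Otherwise $\Gamma(a)$ is a free abelian group of rank at least two. Applying the Euclidean algorithm to two elements of a basis, and then reducing the other elements, we obtain a basis of arbitrarily small positive numbers. Use these numbers, with repetitions if necessary, as the nonzero differences $a_j'-\ua$ of a new vector $a'$. By Theorem \ref{Chekanov}, $T(a)$ is Hamiltonian isotopic to such tori $T(a')$, and their volumes tend to $V_*(a)$.
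\end{proof}

\section{Proof of Theorem \ref{main} for $d(a)>0$}\label{d>0}
We begin with the competitors. They come from curves in a symplectic quotient, as in the standard constructions of Chekanov tori.

\begin{prop}\label{competitor}
Let $0<A<B$ and $k\ge2$. For the torus $T(A,B,\dots,B)\subset\C^{k+1}$ we have
$$V(A,B,\dots,B)\le\Big(1+\frac1\pi+\frac{2A}{\pi(k+2)B}\Big)\Vol(T(A,\dots,A,B)).$$
\end{prop}

\begin{proof}
Use coordinates $z_0,\dots,z_k$. The functions $\pi|z_0|^2+\pi|z_j|^2$, $1\le j\le k$, generate a Hamiltonian action of a $k$-torus. Consider the set where they all equal $A+B$ and $z_1\ne0$. It is parametrized by
$$z_0=\zeta e^{i(\theta_1+\dots+\theta_k)},\qquad z_j=\rho e^{i\theta_j},\qquad\pi\rho^2=A+B-\pi|\zeta|^2>0.$$
The action on this set is free. The symplectic quotient is the open disc $\{\pi|\zeta|^2<A+B\}$ with its standard form. For a smooth simple closed curve $\gamma$ in the disc, let $L_\gamma$ be its preimage, a Lagrangian torus. The circle $\pi|\zeta|^2=A$ gives $T(A,B,\dots,B)$.

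Any two simple closed curves enclosing area $A$ are Hamiltonian isotopic in the disc. Such an isotopy lifts to $\C^{k+1}$, by extending its Hamiltonian invariantly. So $L_\gamma$ is Hamiltonian isotopic to $T(A,B,\dots,B)$ whenever $\gamma$ encloses area $A$.

The volume element of a Lagrangian is $|dz_0\wedge\dots\wedge dz_k|$. With $w=\rho^k$, this gives
$$\Vol(L_\gamma)=(2\pi)^k\int_\gamma|w\,d\zeta-\zeta\,dw|.$$
The annulus $\{B<\pi|\zeta|^2<A+B\}$, slit along a radius, has area $A$. We let $\gamma$ tend to its boundary, through smoothed boundaries of annular sectors of area $A$. Put $s=|\zeta|$, $s_0=\sqrt{B/\pi}$, $\rho_0=\sqrt{A/\pi}$ and $w_0=\rho_0^k$. In the limit, the outer circle contributes nothing to the integral, and the inner circle contributes $2\pi s_0w_0$. Since $s\,ds=-\rho\,d\rho$, each side of the slit contributes
\begin{align*}
\int(w\,ds-s\,dw)&=s_0w_0+2\int w\,ds\\
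&\le s_0w_0+\frac2{s_0}\int_0^{\rho_0}\rho^{k+1}d\rho=s_0w_0\Big(1+\frac{2A}{(k+2)B}\Big).
\end{align*}
As $(2\pi)^{k+1}s_0w_0=\Vol(T(A,\dots,A,B))$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $d(a)>0$]
By scaling we may assume that $\ua=1$. Write $d=d(a)$.

{\sl The upper bound.} By Theorem \ref{Chekanov} we may replace each $a_j>1$ by $1+d$. If there is only one such entry, then $V(a)\le V_*(a)$. If there are $k\ge2$ of them, apply Proposition \ref{competitor} to these factors and one factor of area $1$. The result is $V(a)\le(1+\frac3{2\pi})V_*(a)<\frac32V_*(a)$.

{\sl The lower bound.} Let $L=\phi(T(a))$ and $W=\Vol(L)$. By Theorem \ref{volume bound}, $W\ge1$. So it suffices to prove that
\begin{equation}\label{goal}
d\le CW^2.
\end{equation}
Here and below, $C$ denotes constants depending only on $n$. Write $a_j=1+m_jd$ with integers $m_j\ge0$. If we vary $d$ and keep $\phi$ and the $m_j$ fixed, then $W$ varies continuously. We may therefore assume that $d$ is rational.

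We first pass to a torus that stays close to the graph of a linear map. Let $m=2n$ and $K=T(1,\dots,1)\subset\C^n$. Identify the base $\R^m$ of $T^*\R^m$ with $\C^n$. The linear map
$$\C^n\times\C^n\to T^*\R^m,\qquad(z,w)\mapsto(x,\xi)=\big(z-\bar w,\,-\tfrac i2(z+\bar w)\big),$$
is symplectic. Let $\widehat L$ be the image of $L\times K$. The symplectic group is connected, so $\widehat L=\psi(T(a_1,\dots,a_n,1,\dots,1))$ for some $\psi\in\Ham(\C^m)$. Thus section \ref{sheaves} applies, and we use its notation $\cF$, $\mathscr N$, $J$, $M$, $\epsilon$. With $\beta(x)=-ix/2$ we have
\begin{equation}\label{near graph}
|\xi-\beta(x)|=|w|\le\sqrt n\quad\text{on }\widehat L.
\end{equation}
The Jacobian of $(z,w)\mapsto z-\bar w$ on $L\times K$ is at most $1$. Hence
\begin{equation}\label{count}
\int_{\R^m}\mathscr N(x)\,dx\le\Vol(K)\,W.
\end{equation}

Let
$$S=\{(x,\,t-j/2):\ \tau_\epsilon\ne0\text{ on }\cH^j(\cF)_{(x,t)}\}\subset\R^m\times\R,$$
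and put $r=\epsilon/(4\sqrt n)$. By (\ref{near graph}), $|\xi-\beta(x)|\le2\sqrt n$ on the part of $\widehat L$ above $B_r(x)$. Apply (S4) with $c=\epsilon/2$, and then Lemma \ref{defect}. For every $y$ in the set of full measure given by that lemma, we get
\begin{equation}\label{spread}
(x,\delta)\in S,\ |x-y|<r\quad\Longrightarrow\quad\delta+\langle\beta(x),x-y\rangle\in J(y)+[0,1].
\end{equation}

Choose a maximal $r/2$-separated subset $\{x_i\}$ of the projection of $S$ to $\R^m$. The balls $U_i=B_{r/2}(x_i)$ cover this projection and have bounded overlap. In each $U_i$ choose a point $y_i$ for which (\ref{spread}) holds and $\mathscr N(y_i)$ is at most the mean of $\mathscr N$ over $U_i$. By (\ref{count}),
\begin{equation}\label{few}
\sum_i\mathscr N(y_i)\le CW.
\end{equation}
By (\ref{spread}), $J(y_i)$ is nonempty, so $\mathscr N(y_i)\ge1$. Hence there are at most $CW$ balls.

Let $\Omega$ be a component of $\bigcup\overline U_i$. Its diameter is at most $CW$. Let $\beta_\Omega$ be the value of $\beta$ at some point of $\Omega$. If $(x,\delta)\in S$ and $x\in U_i\subset\Omega$, then $|x-y_i|<r$ and
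$$|\langle\beta_\Omega-\beta(x),x-y_i\rangle|\le CW.$$
By (\ref{spread}), the number $\delta+\langle\beta_\Omega,x\rangle$ therefore lies within $C_1W$ of the set
$$J_\Omega=\bigcup_{U_i\subset\Omega}\big(J(y_i)+\langle\beta_\Omega,y_i\rangle\big),$$
where $C_1=C_1(n)$. By (\ref{few}), $J_\Omega$ is a union of at most $C_2W$ cosets of $d\Z$, with $C_2=C_2(n)$.

Suppose that $d>2C_2W(C_1W+M)$. Then for each $\Omega$ there is a number $h_\Omega$ whose distance from $J_\Omega$ exceeds $C_1W+M$. Define $h(x)=h_\Omega-\langle\beta_\Omega,x\rangle$ on $\Omega$. The sets $\Omega$ are finitely many disjoint compact sets, so $h$ extends to a bounded continuous function on $\R^m$. By construction,
$$|\delta-h(x)|>M\qquad\text{for all }(x,\delta)\in S.$$
This contradicts Proposition \ref{no gap}. Hence $d\le2C_2W(C_1W+M)$, and (\ref{goal}) follows because $W\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two radii}]
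Here $\Vol(T(a))=(B/A)^{(k-1)/2}V_*(a)$. If $(B/A)^{k-1}\ge9/4$, this exceeds the upper bound $(1+\frac3{2\pi})V_*(a)$ obtained above. If $B\ge2A$, then Proposition \ref{competitor} gives
$$V(a)\le\Big(1+\frac5{4\pi}\Big)V_*(a)<1.4\,V_*(a)<\sqrt2\,V_*(a)\le\Vol(T(a)).\qedhere$$
\end{proof}

\end{document}
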